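\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hL}{\widehat{L}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\bs}{\backslash}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

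\begin{document}

\title{Positive surface subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every irreducible cocompact lattice in a split real semisimple Lie group contains a Zariski dense Hitchin surface subgroup. More generally, we construct Zariski dense closed surface subgroups whenever one simple factor of the ambient group carries a positive structure. This includes the products $\PSL_2(\R)^r$ and the Hermitian groups of tube type. The proof glues random pairs of pants, and uses positivity to replace good pants homology by a convexity argument in a finite-dimensional vector space.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A well-known question of Gromov asks whether every one-ended hyperbolic group contains the fundamental group of a closed hyperbolic surface. The same question has long been asked about cocompact lattices in semisimple Lie groups. Kahn and Markovic answered it for $\PSL_2(\C)$ (\cite{KM12}) by gluing a large number of immersed pairs of pants, whose distribution they controlled by exponential mixing. Their method was extended by Hamenst\"adt to the groups of rank one other than $\mathrm{SO}(2n,1)$ (\cite{Ham}), and by Kahn--Labourie--Mozes to a class of groups that contains all the complex semisimple ones (\cite{KLM}). The groups $\mathrm{SO}(2n,1)$ were treated by Kahn--Rao (\cite{KR}).

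\noindent The theorem of Kahn--Labourie--Mozes rests on a \emph{flip assumption}. Roughly, it says that a pair of pants can be rotated continuously about a cuff until it reaches the opposite side. The assumption fails for split real groups. There a cuff has separate sides, which need not carry the same number of pants, and the excess has to be removed in some other way. For $\PSL_2(\R)$ this is the purpose of the good pants homology developed in the proof of the Ehrenpreis conjecture (\cite{KM15}).

\noindent For split groups of higher rank, surface subgroups of many cocompact lattices have been found by explicit constructions and by bending arithmetic Fuchsian groups (\cite{LR}, \cite{Aud1}, \cite{Aud2}). However, there is often no arithmetic Fuchsian group to bend. This happens for the lattices of $\mathrm{SL}_p(\R)$ defined by a rational division algebra of odd prime degree $p$, and for those of $\PSL_2(\R)^r$, $r\ge2$, defined by a quaternion algebra that does not descend to a smaller field. As far as we know, the question has remained open for general lattices in these groups. In this paper we answer it using total positivity.

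\subsection{Main results}

Let $G$ be a connected semisimple Lie group with trivial centre and no compact factors, and let $\g$ be its Lie algebra. Let $(\mathsf e,\mathsf h,\mathsf f)$ be a non-zero $\mathfrak{sl}_2$-triple in $\g$ that is \emph{even}, so that $\mathrm{ad}\,\mathsf h$ has an eigenspace decomposition $\g=\bigoplus_{k}\g_{2k}$. We denote by $\cF$ the manifold of $G$-conjugates of the parabolic subalgebra $\infty:=\bigoplus_{k\ge0}\g_{2k}$, and we call its points \emph{flags}. It contains $0:=\bigoplus_{k\le0}\g_{2k}$. Two flags are \emph{transverse}, written $x\pitchfork y$, if $(x,y)\in G\cdot(\infty,0)$. Set $U:=\exp\big(\bigoplus_{k>0}\g_{2k}\big)$.

\begin{definition}
Let $N$ be the connected component of $\exp(\mathsf e)$ in $U^\pitchfork:=\{u\in U\mid u0\pitchfork0\}$. The triple is \emph{positive} if $N$ is closed under multiplication.
\end{definition}

\begin{remark}
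By work of Lusztig and of Guichard--Wienhard, $G$ has a positive triple as soon as \emph{one} of its simple factors is split, or Hermitian of tube type, or locally isomorphic to $\mathrm{SO}(p,q)$ with $2\le p<q$, or exceptional with restricted root system $F_4$ (see Section \ref{examples}).
\end{remark}

\noindent A positive triple determines a class of \emph{positive tuples} of flags, which generalizes the cyclically ordered tuples of $\PP^1(\R)$ (Definition \ref{deftuple}). A representation into $G$ of the fundamental group of a closed hyperbolic surface is \emph{positive} if some non-empty invariant subset of the circle at infinity has an equivariant map to $\cF$ sending cyclically ordered tuples to positive tuples. Such a map is injective, so positive representations are faithful.

\begin{thmx}\label{thmA}
Suppose that $G$ is equipped with a positive triple, and let $\Gamma\le G$ be an irreducible cocompact lattice. Then there exist a closed orientable surface $S$ of genus at least two and a positive representation $\pi_1(S)\hookrightarrow\Gamma$ whose image is Zariski dense in $G$.
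\end{thmx}

\noindent For the principal triple of a split group, positive representations are Hitchin (\cite{FG}). For the standard triple of a group of tube type, they are maximal (\cite{BIW}). In general they are Anosov (\cite{GLW}). These facts are not used in the proof.

\subsubsection{Closing up surfaces with boundary.}
There is a similar notion of positivity for compact oriented surfaces with boundary, in which the boundary holonomies are also required to be loxodromic (Definition \ref{defpiece}). Such representations into $\Gamma$ are easy to produce by ping-pong. We deduce Theorem \ref{thmA} from our second main theorem, which says that every one of them can be completed inside $\Gamma$.

\begin{thmx}\label{thmB}
Let $G$ and $\Gamma$ be as in Theorem \ref{thmA}. Let $\Sigma$ be a compact oriented surface with boundary and $\rho\colon\pi_1(\Sigma)\to\Gamma$ a positive representation. Then $\Sigma$ embeds in a closed orientable surface $S$ in such a way that $\rho$ extends to a positive representation $\pi_1(S)\hookrightarrow\Gamma$.
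\end{thmx}

\begin{remark}
When $\Gamma$ is a surface group in $\PSL_2(\R)$, Theorem \ref{thmB} follows from a theorem of Scott (\cite{Scott}).
\end{remark}

\noindent The idea of building pairs of pants from two tripods and three long connections, and of counting them by exponential mixing, is due to Kahn--Markovic (\cite{KM12}, \cite{KM15}). It was carried over to flag manifolds in \cite{KLM}. Our contribution is the way the excess is removed. Positive surfaces can be glued along opposite sides of a cuff whatever their geometry, so it is enough to study the convex cone $\cC$ spanned by their boundaries. A similar cone, for immersed surfaces in a hyperbolic surface, appears in Calegari's work (\cite{Cal}).

\noindent The argument has three steps. First, a suitable average of pants with cuffs of length about $2t$ has a boundary that is exponentially small in $t$. Second, each of these long cuffs can be traded for $O(t)$ cuffs from a fixed finite list. Third, the pants can be regrouped so that $\Sigma$ occurs with a weight independent of $t$. Letting $t\to\infty$, we find that a finite-dimensional section of $\cC$ containing $\partial\Sigma$ is a vector space. Hence $-\partial\Sigma$ belongs to $\cC$.

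\noindent In contrast with \cite{KM12} and \cite{KLM}, our surfaces are not claimed to be nearly Fuchsian. The method says nothing about groups without a positive triple, or about non-uniform lattices.

\section{Positive configurations of flags}

We identify $G$ with the identity component of $\mathrm{Aut}(\g)$. An even triple integrates to a homomorphism $\PGL_2(\R)\to\mathrm{Aut}(\g)$ that sends $\PSL_2(\R)$ into $G$. We denote by
\[
a_t,\qquad\sigma,\qquad J
\]
the images of $z\mapsto e^tz$, $z\mapsto-1/z$ and $z\mapsto-z$. Let $L$ be the centralizer of $\mathsf h$ in $G$, and set
\[
\hG:=G\cup GJ,\qquad \hL:=L\cup LJ,\qquad U^-:=\sigma U\sigma .
\]
The group $\hL$ has finitely many connected components. The elements $a_t$ and $J$ act by scalars on each $\g_{2k}$, so they are central in $\hL$.

\noindent The group $\hG$ acts on $\cF$. The stabilizer of $\infty$ is $U\hL$ and the stabilizer of $(\infty,0)$ is $\hL$. Transversality is an open, symmetric and $\hG$-invariant relation. The flags transverse to $\infty$ form a dense open set on which $U$ acts simply transitively. We identify $\PP^1(\R)$ with the $\PSL_2(\R)$-orbit of $\infty$, so that $z\in\R$ is the flag $\exp(z\mathsf e)0$.

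\subsection{Examples}\label{examples}
The following triples are positive.
\begin{itemize}
\item For $G=\PSL_2(\R)^r$ and $\varepsilon\in\{\pm1\}^r$, multiply $\mathsf e$ and $\mathsf f$ by $\varepsilon_\nu$ in the $\nu$-th component of the diagonal triple. Then $N$ is the orthant $\{z\in\R^r\mid\varepsilon_\nu z_\nu>0\ \forall\nu\}$.
\item For $G$ split, take the principal triple. Then $N$ is the totally positive unipotent semigroup (\cite{Lus}, Propositions 5.9 \& 8.14).
\item For $G$ of tube type, $\g_2$ is a Euclidean Jordan algebra with unit $\mathsf e$, and $U^\pitchfork$ corresponds to its invertible elements. Then $N$ is the symmetric cone (\cite{FK}, Theorem III.2.1).
\item For any simple group with a $\Theta$-positive structure, take the $\Theta$-principal triple. Then $N$ is the semigroup $U_\Theta^{>0}$ (\cite{GW}; see also \cite{GLW}, Section 2).
\end{itemize}
Moreover, a positive triple of a direct factor of $G$ is a positive triple of $G$. From now on we fix a positive triple.

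\subsection{Diamonds}
The next three lemmas are known (\cite{FG}; \cite{GLW}, Sections 2 \& 3). We derive them from our definition to keep the paper self-contained.

\noindent For $u,v\in U$ we write $u0\prec v0$ if $u^{-1}v\in N$. This relation is open and transitive, it implies transversality, and it extends the order of $\R$. It is preserved by $U$ and by the open subgroup
\[
L_N:=\{\ell\in L\mid\ell N\ell^{-1}=N\}
\]
of $L$. It is reversed by $J$, because $JNJ$ and $N^{-1}$ are both equal to the component of $\exp(-\mathsf e)$ in $U^\pitchfork$.

\begin{definition}\label{deftuple}
For $n\ge3$ set
\[
\cP_n:=\big\{g(\infty,x_1,\dots,x_{n-1})\ \big\vert\ g\in G,\ x_1\prec\dots\prec x_{n-1}\big\}.
\]
An $n$-tuple of flags is \emph{positive} if it belongs to $\cP_n\cup J\cP_n$. A map to $\cF$ from a subset of the circle with at least three points is \emph{positive} if it sends cyclically ordered tuples to positive tuples.
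\end{definition}

\begin{lemma}\label{tuples}
\begin{enumerate}
\item The sets $\cP_n$ are open. They are stable under cyclic permutations and under the omission of entries. Reversing the order maps $\cP_n$ onto $J\cP_n$.
\item If $(\infty,x_1,\dots,x_k)$ is positive and $x_i\prec x_j$ for some $i<j$, then $x_1\prec\dots\prec x_k$.
\item Given a positive map, there is an orientation of the circle for which it sends all cyclically ordered triples into $\cP_3$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The set $\cP_n$ is connected and consists of pairwise transverse tuples. Consider a path of pairwise transverse tuples starting in $\cP_n$. Lifting its first entry to $G$, we can write it as $g_s(\infty,u_{1,s}0,\dots,u_{n-1,s}0)$, where the elements $u_{i,s}^{-1}u_{i+1,s}\in U^\pitchfork$ start in $N$. They must stay in $N$. Hence $\cP_n$ is the connected component of the manifold of pairwise transverse tuples that contains the cyclically increasing tuples of $\PP^1(\R)$. All the assertions follow from this description.

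(2) Write $x_i=u_i0$. The stabilizer of $\infty$ is $U\hL$, so there is an $\ell\in\hL$ such that $u_i^{-1}u_j\in\ell N\ell^{-1}$ for all $i<j$. This component of $U^\pitchfork$ meets $N$, so it equals $N$.

(3) Any two cyclically ordered triples are part of one cyclically ordered tuple. By (1), if the image of one triple is not in $\cP_3$, then the images of all of them are in $J\cP_3$. In that case we reverse the orientation.
\end{proof}

\begin{definition}
A \emph{diamond} with extremities $x\pitchfork y$ is a set of the form $D=gN0$, where $g\in\hG$ and $g(\infty,0)=(x,y)$. Its \emph{opposite} is $D^\vee:=J_{x,y}D=gN^{-1}0$, where $J_{x,y}:=gJg^{-1}$.
\end{definition}

\noindent A diamond is a connected component of the set of flags transverse to $x$ and $y$, and $(x,y,z)$ is positive exactly when $z$ lies in one of them. Therefore there are finitely many diamonds with given extremities, and the order of the extremities is irrelevant. Since $J$ commutes with $\hL$ and with $\sigma$, the involution $J_{x,y}$ depends only on $\{x,y\}$. \emph{It commutes with every element of $\hG$ that fixes $x$ and $y$.}

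\begin{lemma}\label{diamonds}
\begin{enumerate}
\item Let $k,l\ge1$. A tuple $(x,w_1,\dots,w_k,y,z_1,\dots,z_l)$ is positive if and only if $(x,w_1,\dots,w_k,y)$ and $(x,y,z_1,\dots,z_l)$ are positive and there is a diamond $D$ with extremities $x,y$ such that $z_1\in D$ and $w_1\in D^\vee$. In this case $D$ contains every $z_j$ and $D^\vee$ contains every $w_i$.
\item Let $(x',x,y,y')$ be positive. Let $D'$ be the diamond with extremities $x',y'$ containing $x,y$, and let $D$ be the diamond with extremities $x,y$ whose opposite contains $x',y'$. Then $\overline D\subseteq D'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If the tuple is positive, we may assume that $x=\infty$, $y=0$ and
\[
w_1\prec\dots\prec w_k\prec0\prec z_1\prec\dots\prec z_l,
\]
and then $D=N0$ has the required properties. Conversely, we may assume that $x=\infty$, $y=0$ and $D=N0$. Then $w_1\prec0\prec z_1$, and Lemma \ref{tuples}(2) gives the whole chain above.

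(2) For $z\in D$ the tuple $(x',x,z,y,y')$ is positive by (1), so $D\subseteq D'$. The hypotheses remain true when $(x',y',D')$ is translated by an element of a small symmetric neighbourhood $O$ of the identity in $G$. Hence $\overline D\subseteq OD\subseteq D'$.
\end{proof}

\noindent A \emph{tree of polygons} is a family of subsets $Z_v$ of the circle, each with at least three points, indexed by the vertices of a tree. We require that for every edge $vw$ the sets $Z_v$ and $Z_w$ share two points $x,y$, and that the chord $xy$ separates the polygons indexed by the two halves of the tree.

\begin{lemma}\label{tree}
Let $\xi\colon\bigcup_vZ_v\to\cF$ be positive on each polygon of a tree of polygons. Suppose that, for each edge, $\xi$ sends $Z_v\setminus\{x,y\}$ and $Z_w\setminus\{x,y\}$ into opposite diamonds with extremities $\xi(x),\xi(y)$. Then $\xi$ is positive.
\end{lemma}
\begin{proof}
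A finite set of points lies in the union of the polygons of a finite subtree. We add these polygons one at a time and apply Lemma \ref{diamonds}(1).
\end{proof}

\subsection{Loxodromic elements}
An element $c\in G$ is \emph{loxodromic} if $c=x\lambda x^{-1}$, where $x\in\hG$ and $\lambda\in L$ has all its eigenvalues on $\mathrm{Lie}(U)$ of modulus greater than one. We set $c^+:=x\infty$ and $c^-:=x0$. The powers of $c$ move every flag transverse to $c^-$ towards $c^+$, and $c^{-1}$ is loxodromic with the two flags exchanged. In particular $c^\pm$ depend only on $c$, and they are fixed by its centralizer. We need the following form of the closing lemma.

\begin{lemma}\label{closing}
Let $M\subseteq G$ be a compact set such that $m\infty\pitchfork0$ for all $m\in M$. There exist $t_0>0$ and a compact set $C\subseteq L$ such that every product
\[
a_{t_1}m_1\cdots a_{t_k}m_k,\qquad k\ge1,\quad t_i\ge t_0,\quad m_i\in M,
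\]
is loxodromic and conjugate to an element of $a_{t_1+\dots+t_k}C^k$.
\end{lemma}
\begin{proof}
Choose closed balls $Q^+$ about $\infty$ and $Q^-$ about $0$ such that every flag of $Q^+\cup MQ^+$ is transverse to every flag of $Q^-$. If $t_0$ is large, then
\[
a_tMQ^+\subseteq Q^+\qquad\text{and}\qquad a_{-t}M^{-1}Q^-\subseteq Q^-\qquad\forall\ t\ge t_0.
\]
Write $g_i=a_{t_i}m_i$, with indices modulo $k$. By Brouwer's fixed point theorem there are flags $y_i\in Q^+$ and $z_i\in m_{i-1}^{-1}Q^-$ such that $g_i(y_{i+1},z_{i+1})=(y_i,z_i)$. We have $(y_i,z_i)=x_i(\infty,0)$ for a unique $x_i\in U^-U$, which lies in a compact set depending only on $M$ and $Q^\pm$. Then $\lambda_i:=x_i^{-1}g_ix_{i+1}$ belongs to $L$, and
\[
m_ix_{i+1}=(a_{-t_i}x_ia_{t_i})\cdot(a_{-t_i}\lambda_i)\in U^-U\cdot L.
\]
The left-hand side is bounded and sends $\infty$ into $MQ^+$. So it stays in a compact subset of the open cell $\{g\mid g\infty\pitchfork0\}\cong U^-\times U\times L$. Therefore $a_{-t_i}\lambda_i$ lies in a fixed compact set $C\subseteq L$. The product $g_1\cdots g_k$ is conjugate to $\lambda_1\cdots\lambda_k$. After increasing $t_0$, each $\lambda_i$ at least doubles a fixed norm on $\mathrm{Lie}(U)$, so this product is loxodromic.
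\end{proof}

\section{Positive surfaces}

A \emph{marked surface} is a compact connected oriented surface $\Sigma$ with non-empty boundary, together with a finite subset of $\partial\Sigma$ that meets every boundary component. We assume either that $\chi(\Sigma)<0$, or that $\Sigma$ is a disc with at least three marked points. We write $\Sigma=\pi\bs(\HH\cup\Omega)$, where $\pi=\pi_1(\Sigma)$ is a convex cocompact Fuchsian group and $\Omega$ is the complement of its limit set in the circle. Let $Z\subseteq\Omega$ be the preimage of the marked points. Its cyclic order does not depend on the hyperbolic structure.

\begin{definition}\label{defpiece}
A \emph{piece} is a marked surface $\Sigma$ with a representation $\rho\colon\pi\to G$ and a positive $\rho$-equivariant map $\xi\colon Z\to\cF$. It is a \emph{positive surface} if $\chi(\Sigma)<0$ and every boundary component has loxodromic holonomy. In that case we call $\rho$ positive. We say that the surface is \emph{in} $\Gamma$ if $\rho(\pi)\subseteq\Gamma$.
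\end{definition}

\begin{lemma}\label{extension}
Let $(\Sigma,\rho,\xi)$ be a positive surface. Let $W$ be the set of attracting fixed points $\gamma^+$ of those $\gamma\in\pi$ for which $\rho(\gamma)$ is loxodromic. Then $\xi(\gamma^+):=\rho(\gamma)^+$ extends $\xi$ to a positive map on $Z\cup W$.
\end{lemma}
\begin{proof}
Two elements of $\pi$ with the same attracting point have a common positive power, so the extension is well defined. Each of the two arcs bounded by $\gamma^\pm$ contains a component of $\Omega$, so $Z$ accumulates at $\gamma^+$ from both sides. For a small open arc $I\ni\gamma^+$ with endpoints in $Z$, let $D_I$ be the diamond with extremities $\xi(\partial I)$ containing $\xi(Z\cap I)$.

Choose a second such arc $I'$ with closure in $I$. For large $n$ we have $\gamma^n\overline I\subseteq I'$. By Lemma \ref{diamonds}(2), $\rho(\gamma)^nD_I\subseteq D_{I'}$ and $\overline{D_{I'}}\subseteq D_I$. The open set $D_I$ contains a flag transverse to $\rho(\gamma)^-$, and its iterates converge to $\rho(\gamma)^+$. Hence $\rho(\gamma)^+\in D_I$.

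Now take a finite subset of $Z\cup W$. Surround its points in $W$ by arcs $I$ as above, whose closures are disjoint and contain no other point of the subset. Starting from a positive tuple in $\xi(Z)$ that includes the images of the endpoints of these arcs, we insert the flags $\rho(\gamma)^+$ one at a time by Lemma \ref{diamonds}(1).
\end{proof}

\subsection{Cutting and gluing}
From now on $\Gamma$ is an irreducible cocompact lattice in $G$.

\begin{definition}
A \emph{cuff} is a pair $(c,D)$, where $c\in\Gamma$ is loxodromic and $D$ is a $c$-invariant diamond with extremities $c^\pm$. Cuffs are taken up to conjugation by $\Gamma$ and up to replacing $c$ by $c^{-1}$. We denote by $\cV$ the real vector space generated by the cuffs $[c,D]$, subject to the relations
\[
[c,D^\vee]=-[c,D].
\]
We give $\cV$ the quotient $\ell^1$-norm, and we write $[c;x]:=[c,D]$ for any flag $x\in D$.
\end{definition}

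\begin{lemma}\label{finite}
Let $Y\subseteq G$ be compact. There are only finitely many cuffs $(c,D)$ such that $c$ is $\hG$-conjugate to an element of $Y$.
\end{lemma}
\begin{proof}
Write $\hG=\Gamma Q$ with $Q$ compact. Then $c$ is $\Gamma$-conjugate to an element of the finite set $\Gamma\cap QYQ^{-1}$.
\end{proof}

\noindent Let $\Sigma$ be a positive surface in $\Gamma$. Let $I$ be a component of $\Omega$ and $\gamma$ a generator of its stabilizer. By Lemma \ref{extension}, the set $\xi(Z\cap I)$ lies in one diamond $D$ with extremities $\rho(\gamma)^\pm$, and the rest of $\xi(Z)$ lies in $D^\vee$. The diamond $D$ is $\rho(\gamma)$-invariant, so each boundary component determines a cuff $(\rho(\gamma),D)$. We denote the sum of these cuffs by $\partial\Sigma\in\cV$, and we define the convex cone
\[
\cC:=\Big\{\sum_{i=1}^n\lambda_i\,\partial\Sigma_i\ \Big\vert\ n\ge0,\ \lambda_i\ge0,\ \Sigma_i\text{ a positive surface in }\Gamma\Big\}.
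\]

\begin{lemma}\label{cut}
Let a positive surface $\Sigma$ in $\Gamma$ be cut, along disjoint simple closed curves with loxodromic holonomy, into surfaces $\Sigma_i$ of negative Euler characteristic. Then the $\Sigma_i$ are positive surfaces in $\Gamma$, and $\partial\Sigma=\sum_i\partial\Sigma_i$.
\end{lemma}
\begin{proof}
Every complementary arc of the limit set of $\pi_1(\Sigma_i)\le\pi$ meets $Z$. So we can mark $\Sigma_i$ with finitely many $\pi_1(\Sigma_i)$-orbits in $Z$ and restrict $\xi$. By Lemma \ref{extension}, the resulting cuffs do not depend on this choice, and the two sides of a cutting curve give opposite diamonds.
\end{proof}

\noindent For split groups, the next statement is a case of the gluing theorem of Fock--Goncharov (\cite{FG}, Section 7).

\begin{proposition}\label{glue}
Let $\Sigma$ be a positive surface in $\Gamma$ such that $-\partial\Sigma\in\cC$. Then the conclusion of Theorem \ref{thmB} holds for $\Sigma$.
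\end{proposition}
\begin{proof}
We have $\partial\Sigma+\sum_i\lambda_i\partial\Sigma_i=0$ with $\lambda_i>0$. This is a linear system in the $\lambda_i$ with integer coefficients, so it also has a positive rational solution. Clearing denominators, we obtain a finite list of positive surfaces in $\Gamma$ that contains $\Sigma$ and whose boundaries add up to zero. Take each of them twice. Then every cuff occurs as often as its opposite, and a cuff equal to its own opposite occurs an even number of times.

We can therefore pair off the boundary components so that paired components carry opposite cuffs. Glue the surfaces and their flat $\Gamma$-bundles along these pairs, using elements of $\Gamma$ that match the holonomies and send one diamond to the opposite of the other. The component containing $\Sigma$ is a closed surface $S$ with $\chi(S)<0$, carrying a representation into $\Gamma$ that extends $\rho$.

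Choose a hyperbolic metric on $S$ for which the gluing curves are geodesics. Their lifts cut $\HH$ into a tree of polygons. Send the endpoints of each lift to the fixed flags of its holonomy. This equivariant map is positive on each polygon by Lemma \ref{extension}, and adjacent polygons go to opposite diamonds by construction. So it is positive by Lemma \ref{tree}. If $S$ is not orientable, we replace it by its orientation double cover, to which $\Sigma$ lifts.
\end{proof}

\subsection{Attaching bands}
Let $(\Sigma,\rho,\xi)$ be a piece. A \emph{gap} is a component $u$ of $\Omega\setminus Z$. It has trivial stabilizer in $\pi$. We denote its initial and terminal points by $u^-$ and $u^+$. Cutting the circle at $u$ orders $Z$ linearly, from $u^+$ to $u^-$. Let $E_u$ be the diamond with extremities $\xi(u^\pm)$ whose opposite contains the rest of $\xi(Z)$.

\begin{definition}
A \emph{frame} at $u$ is an element $p\in G$ such that $p^{-1}\xi$ takes values in $U0$ and is strictly increasing for this order on $Z$ and the relation $\prec$.
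\end{definition}

\begin{lemma}\label{frames}
\begin{enumerate}
\item The map $\xi$ remains positive if, in each gap $u$ of an arbitrary set of gaps, we add one point and send it into $E_u$.
\item An element $p\in G$ is a frame at $u$ if and only if $p\infty\in E_u$ and $p^{-1}\xi(u^+)\prec p^{-1}\xi(u^-)$. In particular, the frames at $u$ form an open set.
\item After possibly reversing the orientation of $\Sigma$, every gap has a frame.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from Lemma \ref{tree}. Part (2) follows from Lemmas \ref{diamonds}(1) and \ref{tuples}(2), applied to the tuples $(p\infty,\xi(u^+),\dots,\xi(u^-))$. For (3), choose the orientation given by Lemma \ref{tuples}(3) and a third point $z\in Z$. By definition, a triple of $\cP_3$ can be prolonged to a quadruple of $\cP_4$. After a cyclic permutation, we get a flag $y$ with $(y,\xi(u^+),\xi(z),\xi(u^-))\in\cP_4$. This quadruple equals $p(\infty,x_1,x_2,x_3)$ with $p\in G$ and $x_1\prec x_2\prec x_3$, and $p$ is a frame by (2).
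\end{proof}

\noindent A \emph{framed piece} is a piece with a non-empty compact set $K_u$ of frames at every gap, such that $K_{\gamma u}=\rho(\gamma)K_u$. Its \emph{translate} by $x\in\hG$ is given by $(x\rho x^{-1},x\xi,xK_u)$.

\noindent Take finitely many translates of framed pieces, and pair off \emph{all} the boundary arcs between consecutive marked points. Join each pair by a rectangular band, compatibly with the orientations. Suppose that the resulting marked surface is connected and has negative Euler characteristic. For each band, choose gaps $u,u'$ above its two ends, a \emph{length} $t>0$, and a \emph{holonomy}
\[
g\in G\cap K_u\,a_t\sigma\,K_{u'}^{-1}.
\]
Since $a_t\sigma$ is an involution, this condition is symmetric in the two ends.

\noindent We use the holonomies to glue the flat bundles of the pieces. In the universal cover, the piece adjacent to a given one across $u$ is the $g$-translate of the second piece, with $u'$ facing $u$. This defines a representation of the fundamental group of the new surface, and an equivariant map on the lifts of its marked points. We call the result an \emph{assembly}. It does not change if $(u,u',g)$ is replaced by $(\gamma u,\gamma'u',\rho(\gamma)g\rho'(\gamma')^{-1})$, where $\rho$ and $\rho'$ are the representations of the two pieces. It is in $\Gamma$ if the pieces and the holonomies are.

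\begin{proposition}\label{bands}
Given a finite list of framed pieces, there exist $t_0>0$ and a compact set $C\subseteq L$ with the following properties. Every assembly of any number of translates of these pieces, with all bands of length at least $t_0$, is a positive surface. The holonomy of a boundary component that runs along bands of lengths $t_1,\dots,t_k$ is $\hG$-conjugate to an element of $a_{t_1+\dots+t_k}C^k$.
\end{proposition}
\begin{proof}
Let $p\in K_u$ and $r=pa_{t/2}$. As $t\to\infty$, the flags $r^{-1}\xi(u^\pm)$ tend to $0$. This is uniform in $p$ and $u$, because the $K_u$ are compact and there are finitely many orbits of gaps. So for large $t$,
\[
-1\prec r^{-1}\xi(u^+)\prec r^{-1}\xi(z)\prec r^{-1}\xi(u^-)\prec1\qquad\forall\ z\in Z\setminus\{u^\pm\}.
\]
It follows that $\big(\xi(u^-),r(1),r(-1),\xi(u^+)\big)$ is positive, that $r(\pm1)\in E_u$, and that $\xi(u^\pm)\in rD_0$. Here $D_0$ is the diamond with extremities $\pm1$ containing $0$.

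Consider a band in the universal cover of an assembly. At its two ends we have translated frames $p$ and $q$ with $q=pa_t\sigma$. Then $r=pa_{t/2}$ and $r'=qa_{t/2}$ satisfy $r'=r\sigma$. Hence $r'(\pm1)=r(\mp1)$ and $r'D_0=rD_0^\vee$. Cut the band across its middle into two quadrilaterals, and send the two new vertices to $r(\pm1)$. The lifted pieces and these quadrilaterals form a tree of polygons to which Lemma \ref{tree} applies. Therefore the assembly is a piece.

Now follow a lift of a boundary component. It leaves a piece through a gap with frame $p_i$, and enters the next piece through a gap with frame $q_i=p_ia_{t_i}\sigma$. It then leaves that piece through the adjacent gap, with frame $p_{i+1}$. Its holonomy $c$ satisfies $p_{k+1}=cp_1$, so
\[
p_1^{-1}cp_1=a_{t_1}m_1\cdots a_{t_k}m_k,\qquad m_i:=\sigma q_i^{-1}p_{i+1}.
\]
The $m_i$ lie in the union of the sets $\sigma K_u^{-1}K_v$, where $u\ne v$ are adjacent gaps of a piece in the list. This union is compact. Its elements $m$ satisfy $m\infty\pitchfork0$, because the flags of $E_u$ are transverse to those of $E_v$ by Lemma \ref{frames}(1). We conclude by Lemma \ref{closing}.
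\end{proof}

\section{Random pairs of pants}

We normalize the bi-invariant Haar measure of $\hG$ so that $\Gamma\bs G$ has volume one. The analytic input is the following theorem. It follows from (\cite{KlM}, Section 3) and the strong spectral gap for irreducible lattices (\cite{KS}).

\begin{theorem}[Exponential mixing]\label{mixing}
There exist $A,\delta>0$ and an integer $l$ such that, for all $F,F'\in C^\infty(\Gamma\bs G)$ and $t\ge0$,
\[
\Big\lvert\int_{\Gamma\bs G}F(z)F'(za_t)\,dz-\int F\int F'\Big\rvert\le Ae^{-\delta t}\,\lVert F\rVert_{C^l}\lVert F'\rVert_{C^l}.
\]
\end{theorem}

\noindent Let $B$ be a compact neighbourhood of the identity in $G$. A \emph{bump function} is a smooth function $\varphi\ge0$ of integral one, supported in the interior of $B$. Its \emph{kernel} is
\[
k_t(g):=\int_G\varphi(b)\,\varphi(g^{-1}ba_t\sigma)\,db,
\]
which vanishes outside $Ba_t\sigma B^{-1}$. Set $\cX:=\{(x,y)\in\hG^2\mid x^{-1}y\in G\}$.

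\begin{corollary}\label{kernel}
Uniformly for $(x,y)\in\cX$,
\[
\sum_{\gamma\in\Gamma}k_t(x^{-1}\gamma y)=1+O(e^{-\delta t}).
\]
\end{corollary}
\begin{proof}
Put $F_x(z)=\sum_\gamma\varphi(x^{-1}\gamma z)$. The sum equals $\int_{\Gamma\bs xG}F_x(z)F_y(za_t\sigma)\,dz$. The functions $F_x$ have integral one, and their $C^l$-norms are bounded because $\Gamma$ is cocompact. If $x\in G$, we apply Theorem \ref{mixing}. Otherwise we first substitute $z\mapsto zJ$, using that $J$ commutes with $a_t\sigma$.
\end{proof}

\subsection{Shortening cuffs}

\begin{proposition}\label{ladder}
There is a finite-dimensional subspace $\cV_0\subseteq\cV$ with the following property. Let $Y\subseteq L$ be compact, and let $s$ be sufficiently large in terms of $Y$. For every cuff $(c,D)$ such that $c$ is $\hG$-conjugate to an element of $a_sY$, there exists $z\in\cV_0$ with
\[
[c,D]+z\in\cC\qquad\text{and}\qquad\lVert z\rVert\le s.
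\]
\end{proposition}
\begin{proof}
The group $L_N$ has finitely many components, so it is generated by a compact symmetric neighbourhood $C_0$ of the identity. Consider the disc $\Delta$ with three marked flags $-1,\frac12,2\in\PP^1(\R)$. We name its gaps after the points $0,1,\infty$ that they contain, and we frame it by
\[
K_0=\{\sigma\},\qquad K_1=\omega B,\qquad K_\infty=C_0.
\]
Here $\omega\in\PSL_2(\R)$ sends $\infty$ to $1$, and $B$ is small. Fix $T\ge1$ larger than the constant $t_0$ of Proposition \ref{bands} for $\Delta$. We also take $T$ so large that the sums of Corollary \ref{kernel} are positive at $t=T$ for some bump function. These choices do not depend on $Y$.

Write $c=xa_s\ell x^{-1}$ with $\ell\in Y$. For large $s$ we have $x(\infty,0)=(c^+,c^-)$. After multiplying $x$ on the right by one of finitely many fixed elements of $\hL$, we may assume that $D=xN^{-1}0$. Since $cD=D$, the element $\ell$ now lies in a compact subset of $L_N$ that depends only on $Y$. Choose an even integer $n$ with $T\le s/n\le2T$. For large $s$ we can write $\ell=\ell_1\cdots\ell_n$ with $\ell_i\in C_0$. Set
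\[
x_0=x,\qquad x_i=x_{i-1}\ell_ia_{s/n},\qquad\text{so that}\qquad x_n=cx_0.
\]

We assemble the discs $x_0\Delta,\dots,x_{n-1}\Delta$. For $1\le i<n$, join the gap $\infty$ of $x_{i-1}\Delta$ to the gap $0$ of $x_i\Delta$ by a band of length $s/n$ and holonomy
\[
x_{i-1}\ell_i\,a_{s/n}\sigma\,(x_i\sigma)^{-1}=1.
\]
Join $x_{n-1}\Delta$ to $x_0\Delta$ in the same way, with holonomy $x_nx_0^{-1}=c$. This gives an annulus, and all the gaps named $1$ lie on one of its two boundary circles. For $0\le i<n/2$, join the gap $1$ of $x_i\Delta$ to that of $x_{n-1-i}\Delta$ by a band of length $T$. By Corollary \ref{kernel}, its holonomy can be chosen in $\Gamma$.

By Proposition \ref{bands}, the result is a positive surface in $\Gamma$. The boundary component through the marked points $-1$ has holonomy $c$, and its cuff is $[c;x(-1)]=[c,D]$. The last $n/2$ bands are nested like the rungs of a ladder. So there are $n/2+1\le s$ other boundary components, and each runs along at most four bands of length at most $2T$. Their holonomies are conjugate into a compact set that does not depend on $Y$, $s$ or $c$. By Lemma \ref{finite} their cuffs belong to a fixed finite set, and we let $\cV_0$ be its span.
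\end{proof}

\subsection{Cancellation between the two sides}\label{pants}
Let $\Delta$ and $\Delta'$ be framed discs with three marked points each. Number their gaps by $i\in\Z/3\Z$, following the orientation on $\Delta$ and against it on $\Delta'$. Suppose that the sets of frames have the form $p_iB$ on $\Delta$ and $q_iB$ on $\Delta'$. Let $\xi_i$ be the flag of $\Delta$ between the gaps $i$ and $i+1$. Fix a bump function. For $(x,y)\in\cX$ and $\underline\gamma\in\Gamma^3$ set
\[
w_t(x,y,\underline\gamma):=\prod_{i}k_t\big(p_i^{-1}x^{-1}\gamma_i\,y\,q_i\big).
\]
If this weight is not zero, we can join $x\Delta$ to $y\Delta'$ by three bands of length $t$ with holonomies $\gamma_i$. For large $t$, Proposition \ref{bands} shows that the assembly is a positive pair of pants $\Pi(x,y,\underline\gamma)$ in $\Gamma$, with boundary
\begin{equation}\label{pantsboundary}
\partial\Pi(x,y,\underline\gamma)=\sum_i\big[\gamma_i\gamma_{i+1}^{-1};\,x\xi_i\big].
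\end{equation}
It also shows that the elements $\gamma_i\gamma_{i+1}^{-1}$ are conjugate into $a_{2t}Y$, for a compact set $Y\subseteq L$ independent of $t$. For fixed $t$, the vector \eqref{pantsboundary} therefore takes finitely many values. It is locally constant in $(x,y)$, because diamonds are open. We define
\[
\mu_t:=\int_{\Gamma^2\bs\cX}\ \sum_{\underline\gamma\in\Gamma^3}w_t(x,y,\underline\gamma)\,\partial\Pi(x,y,\underline\gamma)\,dx\,dy\ \in\ \cC.
\]

\begin{proposition}\label{balance}
For large $t$ there exists $z_t\in\cV_0$ such that
\[
z_t-\mu_t\in\cC\qquad\text{and}\qquad\lVert z_t\rVert=O(te^{-\delta t}).
\]
\end{proposition}
\begin{proof}
Consider the contribution of the term $i=1$ of \eqref{pantsboundary}. This cuff does not depend on $\gamma_3$. By Corollary \ref{kernel}, the sum over $\gamma_3$ produces a factor $1+O(e^{-\delta t})$. We claim that the main term
\[
\int_{\Gamma^2\bs\cX}\sum_{\gamma_1,\gamma_2}k_t\big(p_1^{-1}x^{-1}\gamma_1yq_1\big)\,k_t\big(p_2^{-1}x^{-1}\gamma_2yq_2\big)\,\big[\gamma_1\gamma_2^{-1};x\xi_1\big]\,dx\,dy
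\]
vanishes. Put $c=\gamma_1\gamma_2^{-1}$ and $\gamma_2y=xz$. The sum over $\gamma_2$ and the integral over $y$ combine into an integral over $z\in G$. With
\[
\Phi(g):=\int_Gk_t(p_1^{-1}gzq_1)\,k_t(p_2^{-1}zq_2)\,dz,
\]
the main term becomes
\[
\int_{\Gamma\bs\hG}\sum_{c\in\Gamma}\Phi(x^{-1}cx)\,[c;x\xi_1]\,dx=\sum_{\{c\}}\int_{\Gamma_c\bs\hG}\Phi(x^{-1}cx)\,[c;x\xi_1]\,dx.
\]
Here $\{c\}$ runs over finitely many loxodromic conjugacy classes of $\Gamma$, and $\Gamma_c$ is the centralizer of $c$. The group $\Gamma_c$ fixes $c^+$ and $c^-$, so it commutes with $J_c:=J_{c^+,c^-}$. Hence $x\mapsto J_cx$ is a measure-preserving involution of $\Gamma_c\bs\hG$. It does not change $x^{-1}cx$, and it moves $x\xi_1$ into the opposite diamond. Each integral is therefore equal to its own negative, which proves the claim.

The terms $i=2,3$ are treated in the same way. By Corollary \ref{kernel}, the total weight in each main term is bounded. So only the error terms remain, and
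\[
\mu_t=\sum_j\epsilon_j[c_j,D_j]\qquad\text{with}\qquad\sum_j\lvert\epsilon_j\rvert=O(e^{-\delta t}),
\]
where the sum is finite and each $c_j$ is conjugate into $a_{2t}Y$. Replacing $D_j$ by $D_j^\vee$ where necessary, we may assume that $\epsilon_j\le0$. Proposition \ref{ladder} gives vectors $\zeta_j\in\cV_0$ with $[c_j,D_j]+\zeta_j\in\cC$ and $\lVert\zeta_j\rVert\le2t$. We take $z_t=\sum_j\lvert\epsilon_j\rvert\,\zeta_j$.
\end{proof}

\section{Closed positive surfaces}

\subsection{Random doubles}
We now show that any given positive surface occurs, with a weight independent of $t$, in a finite sum of the averages of Section \ref{pants}.

\begin{proposition}\label{double}
Let $(\Sigma,\rho,\xi)$ be a positive surface in $\Gamma$. There exist $\eta>0$ and finitely many pairs of framed discs $(\Delta_\tau,\Delta'_\tau)$ whose averages $\mu_{\tau,t}$, formed with a suitable bump function, satisfy
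\[
\sum_\tau\mu_{\tau,t}-\eta\,\partial\Sigma\in\cC\qquad\text{for all large }t.
\]
\end{proposition}
\begin{proof}
\emph{Step 1: a triangulation.} Choose a triangulation of $\Sigma$ with all its vertices on the boundary, in which every triangle has three distinct vertices. To obtain one, thicken a trivalent spine of $\Sigma$ into triangles joined by strips, divide each strip into three rectangles, and cut each rectangle along a diagonal.

By Lemma \ref{frames}(1) we can add marked points, and we can also forget some, without changing $\rho$ or $\partial\Sigma$. So we may assume that each boundary arc between consecutive marked points contains exactly one vertex. The vertices of the lifted triangulation are then identified with the gaps. By Lemma \ref{frames}, after possibly reversing the orientation, we can frame $\Sigma$ by sets $p_uB$ with $p_{\gamma u}=\rho(\gamma)p_u$.

Let $\Sigma'$ be the marked surface $\Sigma$ with the opposite orientation. Choose an orientation-reversing homeomorphism $\psi$ of $\Sigma$ that preserves the set of marked points, and a lift $\widetilde\psi$ to the universal cover. Transport by $\psi$ makes $\Sigma'$ a framed piece in $\Gamma$. Its representation is $\rho'=\rho\circ\psi_*$, its map is $\xi'=\xi\circ\widetilde\psi$, and its frames are $q_uB$, where $q_u=p_{\widetilde\psi(u)}$.

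For each triangle $\tau$ choose a lift, with vertices $u,v,w$ in cyclic order. In what follows, $u^+$ always refers to the orientation of $\Sigma$. Let $\Delta_\tau$ be the disc with marked points $u^+,v^+,w^+$ and flags given by $\xi$. Its three gaps contain $u,v,w$. An increasing map stays increasing on a subset, so $p_uB,p_vB,p_wB$ are sets of frames for $\Delta_\tau$. In the same way, $\xi'$ and $q_uB,q_vB,q_wB$ define a framed disc $\Delta'_\tau$, with the same marked points and the opposite orientation.

\smallskip
\emph{Step 2: two decompositions of a double.} Suppose that for every gap $u$ we are given an element
\begin{equation}\label{family}
g_u\in\Gamma\cap p_uB\,a_t\sigma\,(q_uB)^{-1},\qquad\text{with}\qquad g_{\gamma u}=\rho(\gamma)g_u\rho'(\gamma)^{-1}.
\end{equation}
Join each boundary arc of $\Sigma$ to the same arc of $\Sigma'$ by a band of length $t$, with these holonomies. For large $t$, the assembly $\Sigma_g$ is a positive surface in $\Gamma$. Cut it along curves parallel to the boundary of $\Sigma$. This leaves a copy of $\Sigma$ and a connected surface of negative Euler characteristic containing $\Sigma'$. By Lemma \ref{cut},
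\begin{equation}\label{first}
\partial\Sigma_g-\partial\Sigma\in\cC.
\end{equation}

On the other hand, for an oriented edge $(u,v)$ of the lifted triangulation set
\[
\beta(u,v):=\big[g_ug_v^{-1};\,\xi(u^+)\big].
\]
This depends only on the $\pi$-orbit of $(u,v)$. Let $\Pi_\tau(g)$ be the pair of pants assembled from $\Delta_\tau$ and $\Delta'_\tau$ with holonomies $g_u,g_v,g_w$. By \eqref{pantsboundary},
\[
\partial\Pi_\tau(g)=\beta(u,v)+\beta(v,w)+\beta(w,u).
\]
The marked points $u^+$ and $v^+$ lie on different boundary components of $\Pi_\tau(g)$. So $\xi(u^+)$ and $\xi(v^+)$ lie in opposite diamonds of $g_ug_v^{-1}$, which means that $\beta(v,u)=-\beta(u,v)$. When we sum over $\tau$, the interior edges therefore cancel. The remaining terms are the $\beta(u,v)$ for which $v$ is the gap that follows $u$. Such a term is the cuff of the boundary component of $\Sigma_g$ through the marked point $u^+$. Hence
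\begin{equation}\label{second}
\partial\Sigma_g=\sum_\tau\partial\Pi_\tau(g).
\end{equation}

\smallskip
\emph{Step 3: averaging.} Choose two bump functions $\varphi^0$ and $\varphi$, with kernels $k_t^0$ and $k_t$, such that $\varphi$ is strictly positive on the support of $\varphi^0$. There is then a $\kappa>0$ such that $\varphi(\alpha^{-1}b)\ge\kappa\varphi^0(b)$ for all $b\in G$ and all $\alpha$ close to the identity. Substituting $b\mapsto\alpha^{-1}b$ in the definition of the kernel gives $k_t(\alpha^{-1}g\alpha')\ge\kappa^2k_t^0(g)$ for $\alpha,\alpha'$ close to the identity. So there is a connected open neighbourhood $O$ of the identity in $G$, independent of $t$ and injecting into $\Gamma\bs G$, such that
\begin{equation}\label{domination}
k_t\big(p_u^{-1}x^{-1}\gamma\,y\,q_u\big)\ge\kappa^2\,k_t^0\big(p_u^{-1}\gamma\,q_u\big)\qquad\forall\ x,y\in O,\ \gamma\in\Gamma,
\end{equation}
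for the finitely many vertices $u$ of the chosen lifts. We form the averages $\mu_{\tau,t}$ with $\varphi$.

Choose the family \eqref{family} at random, independently for distinct $\pi$-orbits of gaps, so that the probability of $g_u=\gamma$ is proportional to $k^0_t(p_u^{-1}\gamma q_u)$. These laws are compatible with the equivariance in \eqref{family}. By Corollary \ref{kernel}, their normalizing sums are at least $1/2$ for large $t$. The three vertices of a triangle lie in distinct orbits, so $g_u,g_v,g_w$ are independent.

Suppose that $(g_u,g_v,g_w)$ takes the value $\underline\gamma$ with probability $\theta>0$. By \eqref{domination}, we have $w_t(x,y,\underline\gamma)\ge\kappa^6\theta/8$ on $O\times O$. This set is connected, so on it $\partial\Pi(x,y,\underline\gamma)$ is constant and equal to $\partial\Pi(1,1,\underline\gamma)=\partial\Pi_\tau(g)$. What is left of the integral defining $\mu_{\tau,t}$ is a finite non-negative combination of boundaries of positive pants. Setting $\eta:=\kappa^6\mathrm{vol}(O)^2/8$, we obtain
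\[
\mu_{\tau,t}-\eta\,\mathbb E\big[\partial\Pi_\tau(g)\big]\in\cC.
\]
The proposition follows by summing over $\tau$ and using \eqref{second} and \eqref{first}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Add the relations of Propositions \ref{balance} and \ref{double}, divide by $\eta$, and let $t\to\infty$. This proves the following statement when $v$ is the boundary of a positive surface in $\Gamma$, and hence for every $v\in\cC$:
\begin{equation}\label{approx}
\forall\ \epsilon>0\quad\exists\ z\in\cV_0\quad\text{such that}\quad\lVert z\rVert<\epsilon\quad\text{and}\quad z-v\in\cC.
\end{equation}
Let $\Sigma$ be the given surface. Consider the finite-dimensional space $\cV_1:=\cV_0+\R\,\partial\Sigma$ and the convex cone $\cC_1:=\cC\cap\cV_1$. By \eqref{approx}, the closure of $\cC_1$ contains $-\cC_1$. So this closure is a linear subspace of $\cV_1$. A dense convex subset of a finite-dimensional vector space is the whole space, and therefore $\cC_1$ is itself a linear subspace. It contains $\partial\Sigma$, so $-\partial\Sigma\in\cC$. We conclude by Proposition \ref{glue}.
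\end{proof}

\subsection{Zariski density}
Theorem \ref{thmA} follows from Theorem \ref{thmB} and the next proposition.

\begin{proposition}
There is a positive surface in $\Gamma$ whose holonomy group is Zariski dense in $G$.
\end{proposition}
\begin{proof}
Let $d=\dim G$. Take a disc with $2d$ marked flags on $\PP^1(\R)$, pair off its gaps, and frame the $j$-th pair by $p_jB$ and $q_jB$. Let $t_0$ be given by Proposition \ref{bands}. Let $G_0$ be the product of the simple factors of $G$ in which $\mathsf h$ vanishes, and set
\[
\Gamma_j:=\Gamma\cap\bigcup_{t\ge t_0}p_jB\,a_t\sigma\,(q_jB)^{-1}G_0.
\]
The factor $G_0$ acts trivially on $\cF$ and does not affect whether an element is loxodromic. So any elements $g_j\in\Gamma_j$, $1\le j\le d$, freely generate the holonomy group of a positive surface in $\Gamma$.

We claim that the subgroup $\Lambda_j$ generated by $\Gamma_j$ is Zariski dense. We use the Howe--Moore theorem (\cite{HM}): if $b_t\in G$ diverges in every simple factor, then in any unitary representation $b_t$ converges weakly to the projection onto the $G$-invariant vectors. Choose such elements $b_t\in a_t\sigma G_0$. For a subgroup $\Lambda\le\Gamma$, the sum
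\[
\sum_{\gamma\in\Lambda}\int_G\varphi(b)\,\varphi\big(q_j^{-1}\gamma^{-1}p_j\,b\,b_t\big)\,db
\]
is a matrix coefficient of $b_t$ in $L^2(\Lambda\bs G)$. It tends to $1$ when $\Lambda=\Gamma$. For $t\ge t_0$ only elements of $\Gamma_j$ contribute, so it also tends to $1$ when $\Lambda=\Lambda_j$. Hence $L^2(\Lambda_j\bs G)$ has a non-zero invariant vector. Thus $\Lambda_j$ is a lattice, and the claim follows from Borel's density theorem.

We now choose the $g_j$ inductively. Let $\mathfrak h_j$ be the Lie algebra of the Zariski closure of $\langle g_1,\dots,g_j\rangle$. Any $g_1\in\Gamma_1$ has infinite order, so $\mathfrak h_1\ne0$. The irreducible lattice $\Gamma$ meets every proper connected normal subgroup of $G$ trivially, so $\mathfrak h_j$ is never a proper ideal. If $\mathfrak h_j\ne\g$, the claim therefore provides an element $g_{j+1}\in\Gamma_{j+1}$ that does not normalize $\mathfrak h_j$, and then $\dim\mathfrak h_{j+1}>\dim\mathfrak h_j$. It follows that $\mathfrak h_d=\g$.
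\end{proof}

\subsubsection{Example: quotients of the polydisc.}
Let $\Gamma\le\PSL_2(\R)^r$ be a torsion-free irreducible cocompact lattice and $X=\Gamma\bs\HH^r$. The tangent bundle of $X$ is a direct sum of line bundles $\mathscr L_1,\dots,\mathscr L_r$, one for each factor.

\begin{corollary}
For every $\varepsilon\in\{\pm1\}^r$ there exist a closed oriented surface $S$ of genus at least two and a $\pi_1$-injective map $f\colon S\to X$ such that
\[
\deg f^*\mathscr L_\nu=\varepsilon_\nu\,\chi(S)\qquad\forall\ \nu=1,\dots,r.
\]
\end{corollary}
\begin{proof}
Apply Theorem \ref{thmA} to the triple attached to $\varepsilon$ in Section \ref{examples}, and orient $S$ by Lemma \ref{tuples}(3). The $\nu$-th coordinate of the positive map preserves the cyclic order if $\varepsilon_\nu=1$ and reverses it otherwise. The degree of $f^*\mathscr L_\nu$ is the Euler number of the $\nu$-th action of $\pi_1(S)$ on the circle, which is computed by the orientation cocycle on any orbit. It is therefore $\varepsilon_\nu$ times the Euler number $\chi(S)$ of a hyperbolic structure on $S$.
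\end{proof}

\begin{thebibliography}{KLM24}

\bibitem[Aud23a]{Aud1}
J.~Audibert.
\newblock Zariski-dense Hitchin representations in uniform lattices.
\newblock {\em Preprint}, 2023.

\bibitem[Aud23b]{Aud2}
J.~Audibert.
\newblock Maximal representations in lattices of the symplectic group.
\newblock {\em Preprint}, 2023.

\bibitem[BIW10]{BIW}
M.~Burger, A.~Iozzi, and A.~Wienhard.
\newblock Surface group representations with maximal Toledo invariant.
\newblock {\em Ann. of Math. (2)}, 172:517--566, 2010.

\bibitem[Cal09]{Cal}
D.~Calegari.
\newblock Faces of the scl norm ball.
\newblock {\em Geom. Topol.}, 13:1313--1336, 2009.

\bibitem[FK94]{FK}
J.~Faraut and A.~Kor\'anyi.
\newblock {\em Analysis on symmetric cones}.
\newblock Oxford University Press, 1994.

\bibitem[FG06]{FG}
V.~Fock and A.~Goncharov.
\newblock Moduli spaces of local systems and higher Teichm\"uller theory.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 103:1--211, 2006.

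\bibitem[GLW21]{GLW}
O.~Guichard, F.~Labourie, and A.~Wienhard.
\newblock Positivity and representations of surface groups.
\newblock arXiv:2106.14584, 2021.

\bibitem[GW25]{GW}
O.~Guichard and A.~Wienhard.
\newblock Generalizing Lusztig's total positivity.
\newblock {\em Invent. Math.}, 239, 2025.

\bibitem[Ham15]{Ham}
U.~Hamenst\"adt.
\newblock Incompressible surfaces in rank one locally symmetric spaces.
\newblock {\em Geom. Funct. Anal.}, 25:815--859, 2015.

\bibitem[HM79]{HM}
R.~Howe and C.~Moore.
\newblock Asymptotic properties of unitary representations.
\newblock {\em J. Funct. Anal.}, 32:72--96, 1979.

\bibitem[KLM24]{KLM}
J.~Kahn, F.~Labourie, and S.~Mozes.
\newblock Surface groups in uniform lattices of some semi-simple groups.
\newblock {\em Acta Math.}, 232:79--220, 2024.

\bibitem[KM12]{KM12}
J.~Kahn and V.~Markovic.
\newblock Immersing almost geodesic surfaces in a closed hyperbolic three manifold.
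\newblock {\em Ann. of Math. (2)}, 175:1127--1190, 2012.

\bibitem[KM15]{KM15}
J.~Kahn and V.~Markovic.
\newblock The good pants homology and the Ehrenpreis conjecture.
\newblock {\em Ann. of Math. (2)}, 182:1--72, 2015.

\bibitem[KR25]{KR}
J.~Kahn and Z.~Rao.
\newblock Surface subgroups for cocompact lattices of isometries of $\HH^{2n}$.
\newblock {\em Preprint}, 2025.

\bibitem[KS09]{KS}
D.~Kelmer and P.~Sarnak.
\newblock Strong spectral gaps for compact quotients of products of $\PSL(2,\R)$.
\newblock {\em J. Eur. Math. Soc.}, 11:283--313, 2009.

\bibitem[KlM99]{KlM}
D.~Kleinbock and G.~Margulis.
\newblock Logarithm laws for flows on homogeneous spaces.
\newblock {\em Invent. Math.}, 138:451--494, 1999.

\bibitem[LR16]{LR}
D.~Long and A.~Reid.
\newblock Thin surface subgroups in cocompact lattices in $\mathrm{SL}(3,\R)$.
\newblock {\em Illinois J. Math.}, 60:39--53, 2016.

\bibitem[Lus94]{Lus}
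G.~Lusztig.
\newblock Total positivity in reductive groups.
\newblock In {\em Lie theory and geometry}, volume 123 of {\em Progress in Mathematics}, pages 531--568. Birkh\"auser, 1994.

\bibitem[Sco78]{Scott}
P.~Scott.
\newblock Subgroups of surface groups are almost geometric.
\newblock {\em J. London Math. Soc. (2)}, 17:555--565, 1978.

\end{thebibliography}

\end{document}
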